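\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2.2cm,right=2.2cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\mK}{\mathcal K}
\newcommand{\mM}{\mathcal M}
\newcommand{\mO}{\mathcal O}
\newcommand{\mR}{\mathcal R}
\newcommand{\mS}{\mathcal S}
\newcommand{\mT}{\mathcal T}
\newcommand{\mW}{\mathcal W}
\newcommand{\wi}{\widetilde}
\DeclareMathOperator{\td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
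\newtheorem{eg}[thm]{Example}

\begin{document}

\title[Localization formula for holomorphic torsion]
{An exact localization formula for holomorphic analytic torsion and the K\"ohler--Roessler conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exact localization formula for the equivariant holomorphic torsion of a compact K\"ahler manifold with a circle action. If the action has a fixed point, the torsion is the sum of an $R$-genus term and a rational function, which proves a conjecture of K\"ohler and Roessler. We compute this function from the torsion of the fixed point set and the determinant of the instanton complex of holomorphic Morse theory. For actions without fixed points we also obtain an exact formula, and we show that rationality can fail. The main step is a uniqueness theorem for additive invariants of K\"ahler manifolds with a circle action.
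\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The localization theorem of Atiyah and Segal \cite{AS68} computes an equivariant index on the fixed point set. The $\eta$-invariant and the analytic torsion depend on the whole spectrum, and the problem is to find out how much of this theorem survives for them. Liu and Ma \cite{LM20} proved that the equivariant $\eta$-invariant of a circle action equals a fixed point contribution up to a rational function. They recently extended this to $\eta$-forms and tori \cite{LM26}. One of their starting points was the work of K\"ohler and Roessler \cite{KR01,KR02} on the holomorphic torsion of Ray and Singer \cite{RS73}, where the corresponding rationality statement was left as a conjecture. In this paper we prove the conjecture and determine the rational function.

Let $X$ be a compact connected K\"ahler manifold on which $S^1$ acts by holomorphic isometries, and let $E$ be an equivariant holomorphic Hermitian vector bundle. For $q\in S^1$ let $T_q(X,E)$ be the equivariant holomorphic torsion \cite{K93}, and write $T=T_1$. With $R_q$ the equivariant $R$-genus of Bismut \cite{B95} and $R=R_1$, put
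\begin{equation}\label{e0.1}
Q_q(X,E)=T_q(X,E)-\int_{X^q}\td_q(TX)\ch_q(E)R_q(TX).
\end{equation}
K\"ohler and Roessler deduced from their arithmetic Lefschetz formula that $Q_q(X,E)$ is a rational function of $q$ outside a finite set, provided that $X$, $E$ and the action have suitable projective models over $\Z$ \cite[Lemma 2.3]{KR02}. They conjectured that rationality holds for every equivariantly projective manifold \cite[Conjecture, p.~82]{KR02}. They also proposed it for every compact K\"ahler manifold with a holomorphic circle action \cite[Remark after Corollary 2.4]{KR02}.

Assume first that $X^{S^1}\ne\emptyset$, and let $A$ be the finite set of $q\in S^1$ with $X^q\neq X^{S^1}$. The normal bundle of a component $F$ of $X^{S^1}$ splits as $N=N_+\oplus N_-$ according to the sign of the weights. Set
\begin{equation}\label{e0.2}
c_F=\rk N_-,\qquad \mS_F=\Sym(N_+^*)\otimes\Sym(N_-)\otimes\det N_- .
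\end{equation}
Symmetric algebras carry the Fock metric: the monomials $e^\alpha$ in an orthonormal basis are orthogonal, and $|e^\alpha|^2=\alpha!$. A subscript $k$ denotes the part of weight $k$. Each $(E\otimes \mS_F)_k$ has finite rank, and it vanishes for $k\gg0$. In this notation the Atiyah--Segal formula says that
\begin{equation}\label{e0.3}
\sum_i(-1)^i\dim H^i(X,E)_k=\sum_F(-1)^{c_F}\sum_i(-1)^i\dim H^i\big(F,(E\otimes\mS_F)_k\big).
\end{equation}
Wu \cite{W03} explained this identity by the spectral sequence of local cohomology along the Bia\l ynicki-Birula cells. This is the instanton complex of holomorphic Morse theory, a version of Kempf's Grothendieck--Cousin complex \cite{Ke78}. Taking determinants gives isomorphisms
\begin{equation}\label{e0.4}
\sigma_k:\det H^\bullet(X,E)_k\longrightarrow\bigotimes_F\Big(\det H^\bullet\big(F,(E\otimes\mS_F)_k\big)\Big)^{(-1)^{c_F}},
\end{equation}
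which are canonical up to sign and do not depend on any metric (Definition \ref{d3.2}). Let $|\sigma_k|$ be the norm of $\sigma_k$ for the $L^2$ metrics on harmonic forms. Finally, with $\psi^n$ the Adams operations, define an additive class by
\begin{equation}\label{e0.5}
J_q(N)=\sum_{n\geq2}\log n\,\big(\ch_q(\psi^nN_+^*)-\ch_q(\psi^nN_-)\big).
\end{equation}
It is a formal power series in $q^{-1}$.

\begin{thm}[See Theorem \ref{t3.3}]\label{t0.1}
Let $X$ be compact, connected and K\"ahler, with $X^{S^1}\neq\emptyset$. On $S^1\setminus A$ the function $Q_q(X,E)$ is the restriction of a rational function whose poles lie in $A\cup\{0,\infty\}$. The Laurent expansion of this function in $|q|>1$ is
\begin{multline}\label{e0.6}
\sum_{k\in\Z}q^k\Big(\log|\sigma_k|^2+\sum_F(-1)^{c_F}\,T\big(F,(E\otimes\mS_F)_k\big)\Big)\\
-\sum_F\int_F\td_q(TX)\ch_q(E)\big(R(TF)+J_q(N)\big).
\end{multline}
\end{thm}

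An equivariantly projective manifold has fixed points. This gives the first assertion below.

\begin{cor}\label{c0.2}
The K\"ohler--Roessler conjecture holds for all equivariantly projective manifolds. More generally, let a compact torus $G$ act on $(X,E)$ by holomorphic isometries, with $X$ compact, connected and K\"ahler and $X^G\neq\emptyset$. Then there are Laurent polynomials $a$ and $b\neq0$ on $G$ such that $b(g)Q_g(X,E)=a(g)$ whenever $X^g=X^G$.
\end{cor}

When the fixed points are isolated, no zeta function of a Laplacian remains in \eqref{e0.6}. Choose unitary eigencoordinates $z$ on $N_+$ and $w$ on $N_-$. Let $|\sigma_k|_0$ be the norm obtained when the vectors $z^\alpha\otimes(\partial_w^\beta/\beta!)\otimes(\partial_{w_1}\wedge\dots\wedge\partial_{w_{c_F}})$ of $\mS_F$ are declared orthonormal.

\begin{cor}\label{c0.3}
If $X^{S^1}$ is finite and nonempty, then for $q\in S^1\setminus A$,
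\begin{equation}\label{e0.7}
T_q(X,E)=\lim_{r\downarrow1}\sum_{k}(rq)^k\log|\sigma_k|_0^2+\int_{X^{S^1}}\td_q(TX)\ch_q(E)R_q(TX).
\end{equation}
\end{cor}

This is a holomorphic counterpart of the Cheeger--M\"uller theorem in the form of Bismut and Zhang \cite{BZ92}, with the instanton complex in place of the Thom--Smale complex. The ordinary torsion can be recovered as well. By the comparison formula of Bismut and Goette \cite{BG00}, $T_{e^{it}}(X,E)$ differs by explicit integrals of characteristic forms and currents from a function which is analytic near $t=0$ and has the value $T(X,E)$ there.

Our last result treats the remaining circle actions on K\"ahler manifolds. It shows that the K\"ahler version of the conjecture is false if fixed points are not required.

\begin{thm}\label{t0.4}
Let $X$ be compact, connected and K\"ahler, with $X^{S^1}=\emptyset$. The periods of $H^1(X,\Z)$ on a loop $q\mapsto q\cdot x$ form a group $d\Z$ with $d>0$. There are isomorphisms $\sigma_k:\det H^\bullet(X,E)_k\to\C$, defined up to sign in \eqref{e3.11} and independent of the metrics, such that for $q\in S^1$ with $q^d\neq1$,
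\begin{equation}\label{e0.8}
T_q(X,E)=\lim_{r\uparrow1}\sum_{k\in\Z}r^{|k|}q^k\log|\sigma_k|^2 .
\end{equation}
This function extends meromorphically to $\C^*$. It is a Laurent polynomial unless the $\C^*$-orbits in the Albanese torus of $X$ are elliptic curves. For the trivial bundle on the elliptic curve of Example \ref{ex3.7}, it is not rational.
\end{thm}

We now describe the proof of Theorem \ref{t0.1}. The argument of \cite{KR01} follows Baum, Fulton and Quart \cite{BFQ79} and embeds $X$ in a projective space. A K\"ahler manifold need not have such an embedding, and its coherent sheaves need not have locally free resolutions. Instead we regard the defect of the formula as an invariant of the pair $(X,E)$. The theorems of Bismut \cite{B95} and Ma \cite{Ma00} show that this invariant does not depend on the metrics, and that it is compatible with smooth divisors and with a restricted class of projective bundles. We then prove that every such invariant which vanishes for trivial actions vanishes identically (Theorem \ref{t2.1}). The reason is that $(x,t)\mapsto(t\cdot x,t)$ is a bimeromorphic self-map of $X\times\PP^1$ which removes the action from the first factor.

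The degeneration relation in Section \ref{s2} is a form of the double point relation of Levine and Pandharipande \cite{LP09}. Blow-ups and divisors serve as a substitute for resolutions in Grivaux's work \cite{G10}, and weak factorization is combined with Quillen metrics by Fu and Zhang \cite{FZ23}. For Theorem \ref{t0.4} we follow Quillen's idea \cite{Q85} of identifying a regularized determinant from its curvature and its divisor. We do not treat torsion forms of positive degree.

The paper has three sections. Section \ref{s1} collects the facts about circle actions and equivariant torsion that we use. Section \ref{s2} proves the uniqueness theorem. Section \ref{s3} constructs $\sigma_k$ and proves the results stated above.

\medskip
\noindent\textbf{Notation.} We work with $G=H\times S^1$, where $H$ is a compact torus, and the action need not be effective. The factor $H$ is needed only for Corollary \ref{c0.2}. Unless stated otherwise, bundles and maps are holomorphic and $G$-equivariant, while submanifolds, divisors and metrics are $G$-invariant. The group acts on sections by $(gs)(x)=g(s(g^{-1}x))$. Weights and fixed components refer to $S^1$. Pull-backs and restrictions are often omitted. We write $\PP(V)$ for the bundle of lines in $V$, $\mO(-1)$ for the tautological bundle, and $1$ for the trivial line bundle with trivial action. The bundle $\mO(D)$ carries the action for which its canonical section is invariant.

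\section{Equivariant holomorphic torsion}\label{s1}

The results of this section are known. In Section \ref{s1.1} we describe the cells of a circle action. In Section \ref{s1.2} we fix our conventions for the torsion, and in Section \ref{s1.3} we state the formulas for Quillen metrics on which the proof rests.

\subsection{Circle actions with fixed points}\label{s1.1}

Let $\mK$ be the class of compact complex $G$-manifolds which admit a K\"ahler metric and have an $S^1$-fixed point on each connected component. The circle action on $X\in\mK$, and on any bundle over $X$, extends to a holomorphic action of $\C^*$. By Frankel's theorem \cite{F59}, the action of $\R_{>0}$ is the gradient flow of an invariant function $\mu$, for any invariant K\"ahler metric. The minimum of $\mu$ on a closed invariant complex submanifold is attained at a fixed point. Hence $\mK$ is stable under passing to closed submanifolds, products, projective bundles and blow-ups along submanifolds.

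For a fixed component $F$ put
\[
X_F^+=\{x\in X:\lim_{t\to0}t\cdot x\in F\},\qquad p_F(x)=\lim_{t\to0}t\cdot x .
\]
We need the Bia\l ynicki-Birula decomposition \cite{CS79,Fu79} together with the linearization of the $\C^*$-action at a fixed point \cite{Sj95}.

\begin{lemma}\label{l1.1}
Let $X\in\mK$, let $E$ be a bundle on $X$, and let $x\in F$. There are a neighbourhood $B_0$ of $x$ in $F$ and a $\C^*$-equivariant open embedding $B_0\times\Omega\to X$, with coordinates $(y,z,w)$, such that:
\begin{enumerate}
\item $\Omega\subset N_{+,x}\times N_{-,x}$ is the union of the $\C^*$-translates of a polydisc in eigencoordinates $(z,w)$;
\item $X_F^+\cap(B_0\times\Omega)=p_F^{-1}(B_0)=\{w=0\}$, and $p_F(y,z,0)=y$;
\item $E$ has a frame of weight vectors on $B_0\times\Omega$.
\end{enumerate}
A given smooth divisor through $x$ can be made a coordinate hyperplane. The sets $X_F^+$ partition $X$. If $F_1,\dots,F_m$ are the fixed components in order of nondecreasing $\mu$, then each $U_i=X_{F_1}^+\cup\dots\cup X_{F_i}^+$ is open.
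\end{lemma}

\begin{proof}
Averaging over $S^1$ gives coordinates near a closed unit polydisc $\mathbb D$ in which the action is diagonal and the divisor is a coordinate hyperplane. It also gives a frame of weight vectors. Let $\mathbb D_\epsilon=\{|y|<1,\ |z|<\epsilon,\ |w|<\epsilon\}$, with $\epsilon<1/2$. A gradient trajectory which starts in $\mathbb D_\epsilon$ and leaves $\mathbb D$ crosses the region $1/2\le\max(|z|,|w|)\le1$. There $\mu$ changes by at least a constant $\kappa>0$ independent of $\epsilon$.

Choose $\epsilon$ so that $|\mu-\mu(F)|<\kappa/3$ on $\mathbb D_\epsilon$. Then such a trajectory never returns to $\mathbb D_\epsilon$, so the coordinates and the frame extend by homogeneity to $\C^*\cdot\mathbb D_\epsilon$. As $t\to0$, a point of this chart converges to $(y,0,0)$ if $w=0$, and passes below the level $\mu(F)$ if $w\neq0$. Every trajectory accumulates at a fixed point as $t\to0$, so the remaining assertions follow.
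\end{proof}

\subsection{Torsion and determinant lines}\label{s1.2}

Let $X$ be a compact K\"ahler $G$-manifold and $E$ a Hermitian bundle. Let $\square_i$ be $(\bar\partial+\bar\partial^*)^2$ on the orthogonal complement of the harmonic forms in $\Omega^{0,i}(X,E)$. For $g\in G$,
\[
T_g(X,E)=\frac{\partial}{\partial s}\Big|_{s=0}\sum_i(-1)^{i+1}i\,\tr\big[g\,\square_i^{-s}\big].
\]
The class $R_g$ is additive. On a line bundle with first Chern class $x$ on which $g$ acts by $\zeta$, it equals $\wi R(\zeta,x)-\wi R(\zeta^{-1},-x)$, where
\[
\wi R(\zeta,x)=\sum_{n\ge0}\Big(\frac{\partial L}{\partial s}(\zeta,-n)+L(\zeta,-n)\sum_{j=1}^n\frac1{2j}\Big)\frac{x^n}{n!},\qquad L(\zeta,s)=\sum_{m\geq1}\frac{\zeta^m}{m^{s}} .
\]
We define $Q_g(X,E)$ by \eqref{e0.1}.

Let $\lambda(X,E)$ be the family of lines $\bigotimes_i(\det H^i(X,E)_\chi)^{(-1)^i}$, indexed by the characters $\chi$ of $G$. They carry the $L^2$ metrics defined by the measure $(2\pi)^{-\dim X}dv_X$. If $\tau=(\tau_\chi)$ is a family of nonzero elements of tensor products of such lines and their inverses, we write
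\[
[\tau]_g=\sum_\chi\chi(g)\log|\tau_\chi|^2 .
\]
An isomorphism $\lambda\to\lambda'$ is regarded as an element of $\lambda'\otimes\lambda^{-1}$. A short exact sequence of complexes with finite dimensional total cohomology gives an isomorphism of determinant lines through its long exact sequence. For a $3\times3$ diagram of such sequences, the isomorphisms given by the rows and by the columns agree up to sign \cite[Chapter I]{KM76}. We call this fact the \emph{nine lemma}. Signs of determinant isomorphisms do not affect norms, and we ignore them.

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $\varphi$ be a characteristic form and let $\mathcal E:0\to E'\to E\to E''\to0$ be an exact sequence of Hermitian bundles. The Bott--Chern class $\wi\varphi(\mathcal E)$ is a form modulo $\im\partial+\im\bar\partial$. It is characterized by three properties \cite[I, Theorem 1.29]{BGS88}: it commutes with pull-back, it vanishes if $\mathcal E$ splits holomorphically and isometrically, and
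\[
-dd^c\wi\varphi(\mathcal E)=\varphi(E)-\varphi(E'\oplus E'').
\]
A change of metric is the case $E''=0$, with the old metric on $E'$.

\subsection{Anomaly, immersion and submersion formulas}\label{s1.3}

Our determinant lines are dual to those of \cite{B95,Ma00}, and our Bott--Chern classes have the opposite sign.

Change the K\"ahler metric and the metric on $E$. Let $Q'_g$ refer to the new metrics, and let $\iota$ be the identity of $\lambda(X,E)$, from the old metrics to the new ones. The anomaly formula \cite[Theorem 2.5]{B95} is
\begin{equation}\label{e1.1}
[\iota]_g+Q'_g(X,E)-Q_g(X,E)=\int_{X^g}\big(\td_g(TX)\ch_g(E)\big)^{\sim}.
\end{equation}

We use two cases of Bismut's immersion formula \cite[Theorem 0.1]{B95}, the equivariant extension of the theorem of Bismut and Lebeau \cite{BL91}. The first is that of the empty submanifold. If $\tau\in\lambda(X,E)\otimes\lambda(X,E')^{-1}\otimes\lambda(X,E'')^{-1}$ is defined by an exact sequence $\mathcal E$, then
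\begin{equation}\label{e1.2}
[\tau]_g+Q_g(X,E)-Q_g(X,E')-Q_g(X,E'')=\int_{X^g}\td_g(TX)\,\wi\ch_g(\mathcal E).
\end{equation}
For the second, let $D$ be a smooth divisor with normal bundle $L$. Give
\[
\mT_D:0\to TD\to TX|_D\to L\to0
\]
the induced metrics, and extend the metric of $L$ to $\mO(D)$. Let $s$ be the canonical section of $\mO(D)$. If $\tau$ is defined by $0\to E(-D)\to E\to E|_D\to0$, then
\begin{multline}\label{e1.3}
[\tau]_g+Q_g(X,E)-Q_g(X,E(-D))-Q_g(D,E)\\
=\int_{X^g\setminus D}\td_g(TX)\ch_g(E)\td^{-1}(\mO(D))\log|s|^2
+\int_{D^g}\td_g^{-1}(L)\,\wi\td_g(\mT_D)\ch_g(E).
\end{multline}
Here we have written out the Bott--Chern current of $\mO(-D)\to\mO$. On a component of $X^g$ contained in $D$ the map is zero, and the current vanishes by its definition. On the other components it is given by \cite[Theorem 3.17]{BGS90}.

Finally, let $p:P=\PP(V)\to X$ be a projective bundle, with K\"ahler metrics on $P$ and $X$. Consider $\mT_p:0\to T_p\to TP\to p^*TX\to0$ and the isomorphism $p^*:\lambda(X,E)\to\lambda(P,E)$. Ma's submersion formula \cite[Theorem 3.1]{Ma00}, which extends that of Berthomieu and Bismut \cite{BB94}, gives
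\begin{equation}\label{e1.4}
[p^*]_g+Q_g(P,E)-Q_g(X,E)=\int_{X^g}\td_g(TX)\ch_g(E)\,\theta_g+\int_{P^g}\wi\td_g(\mT_p)\ch_g(E).
\end{equation}
Indeed, the equivariant torsion form of $p^*E$ is $\ch_g(E)$ times that of $\mO_P$, and $p_*\td_g(T_p)=1$. The form $\theta_g$ collects the torsion form of $\mO_P$, the logarithm of the volume of the fibres, and $-p_*(\td_g(T_p)R_g(T_p))$. We shall only use that $\theta_g$ is determined by the K\"ahler fibration $p^{-1}(X^g)\to X^g$ and the action of $g$ on it.

\section{Additive invariants of circle actions}\label{s2}

This section uses no spectral theory. Its purpose is to prove the following uniqueness theorem.

\begin{thm}\label{t2.1}
Let $\delta$ assign an element of an abelian group to each isomorphism class of pairs $(X,E)$, where $X\in\mK$ and $E$ is a bundle on $X$. Assume that:
\begin{enumerate}
\item[(D1)] $\delta$ is additive for disjoint unions of manifolds and for direct sums of bundles;
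\item[(D2)] $\delta(X,E)-\delta(X,E(-D))=\delta(D,E)$ for every smooth divisor $D\subset X$;
\item[(D3)] $\delta(\PP(V),E)=\delta(X,E)$ if $V$ has positive rank and $S^1$ acts trivially on $V|_{X^{S^1}}$;
\item[(D4)] $\delta(X,E)=0$ if $S^1$ acts trivially on $X$.
\end{enumerate}
Then $\delta=0$.
\end{thm}

In Section \ref{s2.1} we draw the consequences of (D1) and (D2) for degenerations. In Section \ref{s2.2} we compare an arbitrary action with the trivial one. Section \ref{s2.3} removes the restriction on $V$ in (D3), and Section \ref{s2.4} finishes the proof. All manifolds in this section belong to $\mK$.

\subsection{Degenerations}\label{s2.1}

Let $f:\mW\to\PP^1$ be an invariant map. Suppose that $f^*(0)$ is a smooth divisor $\mW_0$, and that $f^*(\infty)=D_1+D_2$ with $D_1,D_2$ smooth. We allow $D_2$ to be empty. Since $\mO(\mW_0)\simeq\mO(D_1+D_2)$, three applications of (D2) give
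\begin{equation}\label{e2.1}
\delta(\mW_0,E)=\delta(D_1,E)+\delta(D_2,E(-D_1))
\end{equation}
for every bundle $E$ on $\mW$.

Let $0\to V'\to V\to V''\to0$ be exact on $X$. On $X\times\PP^1$, with trivial action on $\PP^1$, the bundle $(V\oplus V'(\infty))/V'$ restricts to $V$ over $0$ and to $V'\oplus V''$ over $\infty$. Applying \eqref{e2.1} to this bundle and to its projectivization, we get
\begin{equation}\label{e2.2}
\delta(X,V)=\delta(X,V')+\delta(X,V''),\qquad
\delta(\PP(V),E(j))=\delta(\PP(V'\oplus V''),E(j))
\end{equation}
for all $E$ on $X$ and $j\in\Z$.

Let $Z\subset X$ be a submanifold of positive codimension with normal bundle $N$. Apply \eqref{e2.1} to the blow-up $\mW$ of $X\times\PP^1$ along $Z\times\{\infty\}$, with $D_1=\mathrm{Bl}_ZX$ and $D_2=\PP(N\oplus1)$. This gives
\begin{equation}\label{e2.3}
\delta(X,E)=\delta(\mathrm{Bl}_ZX,E)+\delta(\PP(N\oplus1),E(-1)).
\end{equation}
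If $Z$ is a divisor, the last term must vanish. Any line bundle $L$ on a manifold $Y$ is the normal bundle of the section $\PP(1)$ of $\PP(L\oplus1)$. Using also (D2) for the section $\PP(L)$, we obtain, for all $E$ on $Y$,
\begin{equation}\label{e2.4}
\delta(\PP(L\oplus1),E(-1))=0,\qquad\delta(\PP(L\oplus1),E)=\delta(Y,E).
\end{equation}

Let $D\subset X$ be a smooth divisor and $0\to K\to V|_D\to\eta\to0$ an exact sequence of bundles on $D$. The bundle $V'=\ker(V\to\eta)$ on $X$ is called an \emph{elementary modification} of $V$ of rank $\rk\eta$. On the blow-up $\mW$ of $X\times\PP^1$ along $D\times\{\infty\}$, let $P=\PP(N\oplus 1)$ be the exceptional divisor, and let $\wi V$ be the kernel of the map from $V$ to the pull-back of $\eta$ to $P$. It restricts to $V$ on $\mW_0$ and to $V'$ on $D_1\simeq X$. On $P$ there is an exact sequence
\begin{equation}\label{e2.5}
0\to\eta(1)\to\wi V|_P\to K\to0 .
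\end{equation}
Apply \eqref{e2.1} to $\wi V$ and use \eqref{e2.2} and \eqref{e2.4}. Then apply \eqref{e2.1} to $\PP(\wi V)$. For any $E$ on $X$ we find
\begin{align}
\delta(X,V)&=\delta(X,V')+\delta(D,\eta),\label{e2.6}\\
\delta(\PP(V),E)&=\delta(\PP(V'),E)+\delta\big(\PP(\wi V|_P),E\otimes\mO_P(-1)\big).\label{e2.7}
\end{align}

\subsection{Removing the action}\label{s2.2}

We use three results from complex geometry.
\begin{enumerate}
\item[(a)] For $X\in\mK$, the action $\C^*\times X\to X$ extends to a meromorphic map $\PP^1\times X\dashrightarrow X$ (Sommese \cite{So75}; see also \cite{CS79,Fu79}).
\item[(b)] Embedded resolution of a compact analytic subvariety, and principalization of a coherent ideal to a divisor with simple normal crossings, can be achieved by blow-ups with smooth centres. The centres lie over the singular set and over the zero set of the ideal respectively, and they are preserved by all automorphisms of the data \cite{BM97}, \cite[\S1.2]{AKMW02}.
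\item[(c)] A bimeromorphic map of compact complex manifolds $W\dashrightarrow W'$ factors into blow-ups and blow-downs with smooth centres, compatibly with automorphisms. Each intermediate manifold maps to $W$ or to $W'$ by a projective morphism \cite[Theorem 0.3.1]{AKMW02}.
\end{enumerate}
We apply (c) to a bimeromorphic morphism $W\to W'$ in $\mK$. The intermediate manifolds are then K\"ahler, inherit the action and a fixed point, and map holomorphically to $W'$. So they belong to $\mK$. Since $G$ is connected, we may take the centres connected and of codimension at least two. We call the result a \emph{factorization} of $W\to W'$.

Write $\PP^1_{\rm rot}$ for $\PP^1$ with $S^1$ acting by $t\mapsto qt$ and $H$ acting trivially. For a bundle $V$ on $Y$, let $(Y_0,V_0)$ be the same pair with the same action of $H$ and the trivial action of $S^1$.

\begin{lemma}\label{l2.2}
Let $Y\in\mK$ be connected and let $V$ have rank $r\geq1$. There are $W\in\mK$, bimeromorphic morphisms
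\[
a:W\to Y\times\PP^1_{\rm rot},\qquad b:W\to Y_0\times\PP^1_{\rm rot},
\]
and a divisor $\Delta$ on $W$, not necessarily effective and supported over $\{0,\infty\}$, such that $b^*V_0(-\Delta)$ is obtained from $a^*V$ by finitely many elementary modifications of ranks between $1$ and $r-1$.
\end{lemma}

\begin{proof}
The map $(y,t)\mapsto(t\cdot y,t)$ is an equivariant isomorphism $Y_0\times\C^*\to Y\times\C^*$. By (a), the closure of its graph in $Y_0\times Y\times\PP^1_{\rm rot}$ is analytic. Let $W\in\mK$ be an embedded resolution of this closure.

Over $t\in\C^*$, the formula $v\mapsto t\cdot v$ defines an equivariant isomorphism $u:b^*V_0\to a^*V$. By (a) for $\PP(V\oplus1)$, the map $(y,t)\mapsto[t\cdot e(y):1]$ is meromorphic for every local holomorphic section $e$ of $V$. Hence $u$ is meromorphic on $W$. It becomes holomorphic after we twist its source by a negative multiple of the fibres over $0$ and $\infty$.

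Principalize the product, for $1\leq j\leq r$, of the ideals $I_j$ of $j\times j$ minors of $u$. Each $I_j$ is then invertible, and its zero set has smooth invariant components. Locally some entry of $u$ generates $I_1$, so row and column operations split off this entry. Repeating the argument gives the local form
\[
u=\mathrm{diag}(d_1,\dots,d_r),\qquad d_1\mid d_2\mid\dots\mid d_r,\qquad I_j=(d_1\cdots d_j).
\]
The divisors of the $d_j$ are globally defined. Twisting the source by the divisor of $d_1$, we obtain $u:b^*V_0(-\Delta)\to a^*V$ with $d_1=1$.

If $u$ is not an isomorphism, let $j\geq2$ be the first index for which the divisor of $d_j$ is nonzero, and let $D$ be one of its components. Then $u|_D$ has constant rank $j-1$, so its cokernel $\eta$ is a bundle of rank $r-j+1$ on $D$. The map $u$ factors through $\ker(a^*V\to\eta)$. The new map has the same local form, with $d_j,\dots,d_r$ divided by an equation of $D$. The divisor of $\det u$ has decreased, so the process ends.
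\end{proof}

\subsection{Projective bundles}\label{s2.3}

\begin{prop}\label{p2.3}
For all bundles $V$ and $E$ on $X$, with $r=\rk V\geq1$,
\begin{align}
\delta(\PP(V),E)&=\delta(X,E),\label{e2.8}\\
\delta(\PP(V),E(-j))&=0\qquad(0<j<r).\label{e2.9}
\end{align}
\end{prop}

\begin{proof}
We use induction on $r$, for all bases at once. The case $r=1$ is trivial.

\emph{Step 1. If $V$ has a proper nonzero subbundle, then \eqref{e2.8} holds, and so does \eqref{e2.9} for $j=1$.} By \eqref{e2.2} we may assume that $V$ is a direct sum. For $r=2$ we tensor $V$ with a line bundle and use \eqref{e2.4}. For $r\geq3$, $V$ has a quotient $V''$ with $2\leq\rk V''\leq r-1$. On $Z=\PP(V''^*)\times_X\PP(V)$ the natural pairing is a section of $\mO(1,1)$. Its zero set is the smooth divisor $\PP(K)$, where $K=\ker(V\to\mO(1))$ is a bundle of rank $r-1$ on $\PP(V''^*)$. The induction hypothesis for $Z\to\PP(V)$ gives
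\[
\delta(Z,E(0,-j))=\delta(\PP(V),E(-j)),\qquad\delta(Z,E(-1,-j-1))=0 .
\]
By (D2), $\delta(\PP(V),E(-j))=\delta(\PP(K),E(-j))$. By induction, the right side is $0$ for $j=1$, and it is $\delta(\PP(V''^*),E)=\delta(X,E)$ for $j=0$.

\emph{Step 2. Proof of \eqref{e2.9}.} Suppose first that $V$ has a line subbundle $L$. We may take $V=V'\oplus L$. For $1\le j\le r-2$, (D2) and the induction hypothesis give
\[
\delta(\PP(V),E(-j))-\delta(\PP(V),E\otimes L^{-1}(-j-1))=\delta(\PP(V'),E(-j))=0 .
\]
So \eqref{e2.9} follows from Step 1. For arbitrary $V$, put $Z=\PP(V)\times_X\PP(V)$. Each of the two projections is the projectivization of a bundle with a line subbundle. The first shows that $\delta(Z,E(-j,0))=\delta(\PP(V),E(-j))$, and the second shows that this element is zero.

\emph{Step 3. An elementary modification of $V$ of rank between $1$ and $r-1$ does not change $\delta(\PP(V),E)$.} By \eqref{e2.5} and Step 1, the last term of \eqref{e2.7} equals $\delta(P,E(-1))$. This vanishes by \eqref{e2.4}.

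\emph{Step 4. Proof of \eqref{e2.8}.} We prove \eqref{e2.8} whenever $V$ is pulled back by a submersion $X\to Y$, by induction on $\dim Y$. The case $X=Y$ is the assertion we want. We may assume that $Y$ is connected. For a map $Y'\to Y$ put $X'=X\times_YY'\in\mK$ and
\[
\epsilon(Y')=\delta(\PP(V|_{X'}),E)-\delta(X',E).
\]
By \eqref{e2.4}, $\epsilon(Y)=\epsilon(Y\times\PP^1_{\rm rot})$. Apply Lemma \ref{l2.2} to $(Y,V)$ and factorize $a$. Let $Y''\to Y'$ be one of the blow-ups, with centre $Z$ and normal bundle $N$. Blowing up commutes with base change by a submersion. So \eqref{e2.3} shows that $\epsilon(Y')-\epsilon(Y'')$ is the difference of the two sides of \eqref{e2.8} for the bundle $E(-1)$ on $X\times_Y\PP(N\oplus1)$. On this manifold $V$ is pulled back by the submersion to $Z$, and $\dim Z\leq\dim Y-1$. The difference therefore vanishes, and $\epsilon(Y)=\epsilon(W)$. (There are no centres if $\dim Y=0$.)

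The modifications of Lemma \ref{l2.2} pull back to elementary modifications on $X\times_YW$. By Step 3 we may replace $a^*V$ by $b^*V_0(-\Delta)$ in $\epsilon(W)$. The twist does not change the projective bundle. Finally, $S^1$ acts trivially on the fibre of $b^*V_0$ at every fixed point, so $\epsilon(W)=0$ by (D3).
\end{proof}

\subsection{Proof of Theorem \ref{t2.1}}\label{s2.4}

By \eqref{e2.3} and \eqref{e2.9}, $\delta$ is unchanged by pull-back to a blow-up. By factorization, it is unchanged by pull-back under any bimeromorphic morphism in $\mK$. Moreover, the Koszul complex with terms $\Lambda^iV^*(-i)$ is exact on $\PP(V)$. Together with \eqref{e2.2} and Proposition \ref{p2.3}, this shows that
\begin{equation}\label{e2.10}
\delta(Z,\cdot)=0\quad\Longrightarrow\quad\delta(\PP(V),E(j))=0\ \text{ for all $V,E$ on $Z$ and all }j\in\Z .
\end{equation}

We prove $\delta(X,E)=0$ by lexicographic induction on $(n,r)=(\dim X,\rk E)$. We may assume that $X$ is connected and $r\geq1$. Apply Lemma \ref{l2.2} to $(X,E)$. Its elementary modifications have rank less than $r$ and take place along divisors of dimension $n$. Hence \eqref{e2.4}, \eqref{e2.6} and the induction hypothesis give
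\[
\delta(X,E)=\delta(X\times\PP^1_{\rm rot},E)=\delta(W,a^*E)=\delta(W,b^*E_0(-\Delta)).
\]
Now factorize $b$. Carry $\Delta$ along the factorization, by pull-back at each blow-up and by push-forward at each blow-down. The centres have dimension less than $n$. So by (D2) and \eqref{e2.10}, twisting a pulled-back bundle by a multiple of the exceptional divisor does not change $\delta$. Thus $\delta$ is unchanged at every step, and
\[
\delta(X,E)=\delta(X_0\times\PP^1_{\rm rot},E_0(-\Delta')),
\]
where $\Delta'$ is an integral combination of $X_0\times\{0\}$ and $X_0\times\{\infty\}$. By (D2) and (D4) we may remove $\Delta'$. By \eqref{e2.4} and (D4), what remains is $\delta(X_0,E_0)=0$. \qed

\section{Localization formula for equivariant holomorphic torsion}\label{s3}

We now combine the two preceding sections. Section \ref{s3.1} constructs the isomorphism \eqref{e0.4}. Section \ref{s3.2} states the main result for $G=H\times S^1$, and Section \ref{s3.3} proves it by checking the hypotheses of Theorem \ref{t2.1}. Section \ref{s3.4} derives the corollaries, and Section \ref{s3.5} treats actions without fixed points.

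\subsection{The localization isomorphism}\label{s3.1}

The construction is based on Wu's spectral sequence \cite{W03}. We give the details because we need its naturality.

Let $X\in\mK$. For $S^1$-invariant open sets $U'\subset U$, take the cone of the restriction map $\Omega^{0,\bullet}(U,E)\to\Omega^{0,\bullet}(U',E)$, shifted by $-1$. It computes the local cohomology of $E$ along $U\setminus U'$. Its part of weight $k$ is a direct summand, by averaging. We denote the cohomology of this part by $H^\bullet(U,U')_k$. It satisfies excision.

Fix an ordering of the fixed components for which the sets $U_i$ of Lemma \ref{l1.1} are open. Put $F=F_i$, $c=c_F$, $U=U_i$ and $U'=U_{i-1}$. For $B\subset F$ open, let $U_B=U'\cup p_F^{-1}(B)$. Call $B$ \emph{small} if it is Stein and lies in the base $B_0$ of a chart of Lemma \ref{l1.1}. Let $(e_l)$ be the frame of $E$ in that chart.

\begin{prop}\label{p3.1}
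\leavevmode
\begin{enumerate}
\item If $B$ is small, $H^j(U_B,U')_k$ vanishes for $j\neq c$. For $j=c$ it is, in the chart, the free $\mO(B)$-module on the finitely many monomials
\begin{equation}\label{e3.1}
e_l\,z^\alpha w_1^{-\beta_1-1}\cdots w_c^{-\beta_c-1}\qquad(\alpha,\beta\geq0)
\end{equation}
of weight $k$. These groups define a sheaf of vector spaces $\mM_k(E)$ on $F$.
\item Give \eqref{e3.1} the degree $|\alpha|-|\beta|$. The finite decreasing filtration of $\mM_k(E)$ by degree does not depend on the chart. Neither does the isomorphism $\mathrm{gr}\,\mM_k(E)\simeq(E\otimes\mS_F)_k$ which sends \eqref{e3.1} to
\[
e_l\otimes z^\alpha\otimes(\partial_w^\beta/\beta!)\otimes(\partial_{w_1}\wedge\dots\wedge\partial_{w_c}).
\]
\item There is a canonical isomorphism $H^j(U,U')_k\simeq H^{j-c}(F,\mM_k(E))$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By excision we must compute the local cohomology of $B\times\Omega$ along $\{w=0\}$. The domain $\Omega$ is a logarithmically convex complete Reinhardt domain, hence Stein. So we may use the augmented \v Cech complex of the Stein sets $\{w_j\neq0\}$. Expand in Laurent series in $(z,w)$, and split each series according to the set of $j$ for which the exponent of $w_j$ is negative. This decomposes the complex into finitely many summands. All of them are acyclic except the one in which every exponent of $w$ is negative, and that one lies in degree $c$. The functions $z_j$ and $w_j^{-1}$ have negative weights, so only finitely many monomials have weight $k$.

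(2) The ring generated by the holomorphic functions of pure weight near $p_F^{-1}(B)$ acts on $\bigoplus_k\mM_k(E)(B)$. In a chart, a function acts by multiplication with its Taylor series in $(z,w)$, and monomials with a nonnegative power of some $w_j$ are discarded. Let $I$ and $I'$ be the ideals of functions vanishing on $F$ and on $X_F^+$. The annihilator of $I'^{\,b+1}$ is spanned by the monomials with $|\beta|\le b$. Hence the span of the monomials of degree at least $j$ is
\[
\sum_{a-b\geq j}I^a\cdot\mathrm{Ann}(I'^{\,b+1}),
\]
which is intrinsic.

The associated graded module is a module over $\Sym(N^*)$. The stated isomorphism is linear over this algebra, where $N_+^*$ acts on $\mS_F$ by multiplication and $N_-^*$ by derivations. Two charts therefore differ by a $\Sym(N^*)$-linear automorphism $\phi$ of $E\otimes\mS_F$ of degree zero. By the transformation law for the class of $1/(w_1\cdots w_c)$, the elements of $\mathrm{Ann}(I')$ are canonically sections of $E\otimes\det N_{X_F^+/X}$ over $p_F^{-1}(B)$. So $\phi$ is the identity on the part $\beta=0$. This part is the annihilator of $N_-^*$, and it lies in degrees $\geq0$. Let $m$ be a monomial with $\alpha=0$ and $\beta\neq0$. By induction on $|\beta|$, the element $\phi(m)-m$ is annihilated by $N_-^*$. It has negative degree, so it is zero. By linearity, $\phi$ is the identity.

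(3) Cover $F$ by finitely many small sets. Their intersections are small. An invariant partition of unity shows that the complex defining $H^\bullet(U,U')_k$ is quasi-isomorphic to the total \v Cech complex of those defining the groups $H^\bullet(U_B,U')_k$. By (1), its cohomology is the \v Cech cohomology of $\mM_k(E)$, shifted by $c$. By (2) and Cartan's Theorem B, the cover is acyclic for $\mM_k(E)$. Passing to a common refinement shows that the isomorphism does not depend on the cover.
\end{proof}

The group $G$ acts on the long exact sequences of the pairs $(U_i,U_{i-1})$ in weight $k$, and on those of the filtration of $\mM_k(E)$. By Proposition \ref{p3.1}, all their terms are iterated extensions of subquotients of the spaces $H^\bullet(F,(E\otimes\mS_F)_k)$. So they are finite dimensional and split into generalized eigenspaces for characters of $G$.

\begin{defn}\label{d3.2}
The \emph{localization isomorphism}
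\[
\sigma:\lambda(X,E)\longrightarrow\bigotimes_F\lambda(F,E\otimes\mS_F)^{(-1)^{c_F}}
\]
is obtained by taking the determinants of these exact sequences, character by character.
\end{defn}

The allowed orderings of the fixed components are the linear extensions of the partial order generated by the relation $\overline{X_F^+}\cap X_{F'}^+\neq\emptyset$. Any two of them are connected by allowed transpositions of neighbours. For such a transposition each of the two cells is closed in their union, so the local cohomology along the union is a direct sum. By the nine lemma, $\sigma$ does not depend on the ordering. In particular, it does not depend on any metric.

\subsection{Main result}\label{s3.2}

Fix $h\in H$ and write $g=hq$. Let $A_h=\{q\in S^1:X^{hq}\not\subset X^{S^1}\}$. There are finitely many stabilizers, and a stabilizer containing infinitely many elements $hq$ contains $S^1$. So $A_h$ is finite. For $q\notin A_h$ we have $X^g=\bigsqcup_FF^h$.

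Choose metrics on $X$ and $E$. Define $J_g(N)$ on $F^h$ as in \eqref{e0.5}, and put
\[
Q_g(F,E\otimes\mS_F)=\sum_kq^kQ_h\big(F,(E\otimes\mS_F)_k\big).
\]
Expanding $\td_g(TX)$ at $q=\infty$, we define a formal series in $\C((q^{-1}))$ by
\begin{equation}\label{e3.2}
M(X,E)=[\sigma]_g+\sum_F\Big((-1)^{c_F}Q_g(F,E\otimes\mS_F)-\int_{F^h}\td_g(TX)\ch_g(E)J_g(N)\Big).
\end{equation}

\begin{thm}\label{t3.3}
Let $X\in\mK$. On $S^1\setminus A_h$ the function $q\mapsto Q_{hq}(X,E)$ is the restriction of a rational function whose poles lie in $A_h\cup\{0,\infty\}$. Its Laurent expansion at $\infty$ is $M(X,E)$.
\end{thm}

For $H=\{1\}$ this is Theorem \ref{t0.1}, by \eqref{e3.4} below.

\subsection{Proof of Theorem \ref{t3.3}}\label{s3.3}

Let $\mR$ be the ring of rational functions with poles in $S^1\cup\{0,\infty\}$. Let $\mathcal F$ be the space of functions on $S^1$ modulo those with finite support. Embed $\mR$ diagonally in $\mathcal F\oplus\C((q^{-1}))$, and define the \emph{defect}
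\begin{equation}\label{e3.3}
\delta(X,E)=\big(Q_{hq}(X,E),\,M(X,E)\big)\in\big(\mathcal F\oplus\C((q^{-1}))\big)/\mR .
\end{equation}
We shall show that it satisfies the hypotheses of Theorem \ref{t2.1}.

For $q\notin A_h$ we have $\td_g(TX)=\td_h(TF)\td_g(N)$ on $F^h$, where $\td_g(N)$ is the inverse of $\sum_i(-1)^i\ch_g(\Lambda^iN^*)$. This is a power series in the curvature of $N$ with coefficients in $\mR$. Expanding the geometric series at $q=\infty$ gives
\begin{equation}\label{e3.4}
\td_g(N)=(-1)^{c_F}\ch_g(\mS_F).
\end{equation}
This is an identity of invariant power series, so it also holds for the associated Bott--Chern classes.

It follows that the right sides of \eqref{e1.1} and \eqref{e1.3} belong to $\mR$. The same is true of \eqref{e1.4} in the situation of (D3), since $\theta_g$ is then independent of $q$. The terms $[\iota]_g$, $[\tau]_g$ and $[p^*]_g$ in these formulas are Laurent polynomials. So the independence of $\delta$ from the metrics, (D2) and (D3) all follow from the next proposition.

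\begin{prop}\label{p3.4}
Formulas \eqref{e1.1} and \eqref{e1.3} remain true in $\C((q^{-1}))$ when $Q_g$ is replaced by $M$. So does \eqref{e1.4} if $S^1$ acts trivially on $V|_{X^{S^1}}$.
\end{prop}

We first carry out the computation which accounts for the class $J_g$. Let
\[
\mathcal N:0\to N'\to N\to L\to0
\]
be an exact sequence of Hermitian bundles on $F$ without weight zero, where $L$ is a line bundle. Define $(c,\mS)$ from $N$ and $(c',\mS')$ from $N'$ by \eqref{e0.2}. The action of $L^*\subset N^*$ on $\mS$ gives an exact sequence
\begin{equation}\label{e3.5}
\mathcal E_{\mathcal N}:\quad
\begin{cases}
0\to L^*\otimes\mS\to\mS\to\mS'\to0&\text{if $L$ has positive weight }(c'=c),\\
0\to\mS'\to L^*\otimes\mS\to\mS\to0&\text{if $L$ has negative weight }(c'=c-1).
\end{cases}
\end{equation}
In the second line we use $\det N'_-=L^*\otimes\det N_-$.

\begin{lemma}\label{l3.5}
On $F^h$, modulo $\im\partial+\im\bar\partial$,
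\begin{equation}\label{e3.6}
(-1)^{c'}\,\wi\ch_g(\mathcal E_{\mathcal N})=\td_g^{-1}(L)\,\wi\td_g(\mathcal N)+\td_g(N')J_g(L).
\end{equation}
\end{lemma}

\begin{proof}
Both sides commute with pull-back. We have $\td_g^{-1}(L)=1-\ch_g(L^*)$, so by \eqref{e3.4} both sides are sent by $-dd^c$ to $\td_g(N)\td_g^{-1}(L)-\td_g(N')$. Deform $\mathcal N$ over $\PP^1$ to an isometrically split sequence, as in the uniqueness proof for Bott--Chern classes. A $dd^c$-closed class has the same restriction at $0$ and at $\infty$. So it is enough to treat the split case, in which $\wi\td_g(\mathcal N)=0$.

In this case $\mathcal E_{\mathcal N}$ is the tensor product of $\mS'$ with the sequence for $N=L$. The latter is an orthogonal sum of one isometry and, for each $n\geq1$, one isomorphism of line bundles with constant norm. For positive weight this isomorphism is $z\otimes z^{n-1}\mapsto z^n$. The squared norms are $(n-1)!$ and $n!$, and the target lies in the middle term of \eqref{e3.5}. It contributes $\log n\cdot\ch_g(L^*)^n$. For negative weight it is $\partial_w^n/n!\mapsto\partial_w^{n-1}/(n-1)!$. The squared norms are $1/n!$ and $1/(n-1)!$, and the source lies in the middle term. It contributes $-\log n\cdot\ch_g(L)^n$. In both cases the sum over $n$ is $J_g(L)$, and $(-1)^{c'}\ch_g(\mS')=\td_g(N')$.
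\end{proof}

\begin{proof}[Proof of Proposition \ref{p3.4}]
\emph{Change of metrics.} The isomorphism $\sigma$ and the integrals involving $J_g$ in \eqref{e3.2} do not depend on the metrics. Hence
\[
[\iota]_g+M'(X,E)-M(X,E)=\sum_F(-1)^{c_F}\big([\iota_F]_g+Q'_g(F,E\otimes\mS_F)-Q_g(F,E\otimes\mS_F)\big),
\]
where $\iota_F$ is the identity of $\lambda(F,E\otimes\mS_F)$. Apply \eqref{e1.1} on each $F$, weight by weight, and use \eqref{e3.4}. The result is the right side of \eqref{e1.1} on $X$.

\emph{Divisors.} At a point of $F\cap D$, the circle acts on the normal line $L$ of $D$ either trivially or not. Accordingly, either $F$ is transverse to $D$ (possibly disjoint from it), or $F\subset D$. In the first case we associate with $F$ the exact sequence
\begin{equation}\label{e3.7}
0\to E\otimes\mS_F(-D)\to E\otimes\mS_F\to(E\otimes\mS_F)|_{F\cap D}\to0 .
\end{equation}
In the second case we associate with $F$ the sequence $E\otimes\mathcal E_{\mathcal N}$, where $N'$ is the normal bundle of $F$ in $D$. Let $\tau_F$ be the determinant element of this sequence, raised to the power $(-1)^{c_F}$ in the first case and $(-1)^{c'}$ in the second. We claim that
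\begin{equation}\label{e3.8}
\text{the three localization isomorphisms carry $\tau$ to }\textstyle\bigotimes_F\tau_F .
\end{equation}

On each open set, the inclusion of Dolbeault complexes for $E(-D)\to E$ has a cokernel which is quasi-isomorphic, by restriction, to the Dolbeault complex of $E|_D$. The set $X_F^+\cap D$ is the union of the cells of $D$ attached to the components of $F\cap D$. By the nine lemma for the pairs $(U_i,U_{i-1})$, the element $\tau$ corresponds to the product over $F$ of the determinants of the long exact sequences of local cohomology along $X_F^+$.

Over a small set $B$, Proposition \ref{p3.1}(1) reduces this long exact sequence to a short exact sequence of the sheaves $\mM_k(E(-D))$, $\mM_k(E)$ and $\mM_k(E|_D)$. A distinguished triangle whose terms lie in a single degree is the triangle of the corresponding short exact sequence. So under Proposition \ref{p3.1}(3), the long exact sequence along $X_F^+$ becomes, up to signs and a shift, the cohomology sequence on $F$ of this short exact sequence of sheaves.

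We compute the latter in a chart in which $D$ is a coordinate hyperplane. If $D=\{y_1=0\}$ or $D=\{z_1=0\}$, the sequence is multiplication by that coordinate, followed by restriction to $D$. If $D=\{w_1=0\}$, the local cohomology on $D$ lies in degree $c_F-1$. The sequence is then
\[
0\to\mM_k(E|_D)\xrightarrow{\ \pm w_1^{-1}\ }\mM_k(E(-D))\xrightarrow{\ w_1\ }\mM_k(E)\to0 ,
\]
where the first arrow is the connecting map. Away from $D$ the sequence is an isomorphism. In every case the maps respect the filtrations up to a fixed shift of degree. The associated graded sequence is the weight $k$ part of \eqref{e3.7} or of $E\otimes\mathcal E_{\mathcal N}$, and it is exact. The nine lemma for these finite filtrations proves \eqref{e3.8}.

By \eqref{e3.8}, the series $[\tau]_g+M(X,E)-M(X,E(-D))-M(D,E)$ is a sum over $F$. Each summand consists of $[\tau_F]_g$, three terms $Q_g$, and three integrals involving $J_g$. We compare it with the part of the right side of \eqref{e1.3} which is integrated over $F^h$ and $(F\cap D)^h$.

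Suppose that $F$ is transverse to $D$. Then $N|_{F\cap D}$ is isometric to the normal bundle of $F\cap D$ in $D$, and $L|_{F\cap D}$ is isometric to its normal bundle in $F$. Hence
\[
\wi\td_g(\mT_D)=\wi\td_h(\mT_{F\cap D})\td_g(N).
\]
Apply \eqref{e1.3} to the divisor $F\cap D\subset F$ and the bundles $(E\otimes\mS_F)_k$. By \eqref{e3.4}, the sum of $[\tau_F]_g$ and the three terms $Q_g$ is the required expression. The three integrals cancel. Indeed, for every cohomology class $\alpha$ on $F^h$,
\[
\int_{F^h}\td_h(TF)\big(1-\ch_h\mO(-D)\big)\alpha=\int_{(F\cap D)^h}\td_h(T(F\cap D))\,\alpha .
\]

Suppose that $F\subset D$. Then $\wi\td_g(\mT_D)=\td_h(TF)\wi\td_g(\mathcal N)$, and $\mO(-D)|_F=L^*$ isometrically. By \eqref{e1.2} and Lemma \ref{l3.5}, the sum of $[\tau_F]_g$ and the three terms $Q_g$ is
\[
\int_{F^h}\td_g^{-1}(L)\,\wi\td_g(\mT_D)\ch_g(E)+\int_{F^h}\td_g(TD)\ch_g(E)J_g(L).
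\]
In cohomology, $\td_g(TX)(1-\ch_gL^*)=\td_g(TD)$ and $J_g(N)=J_g(N')+J_g(L)$. So the three integrals from \eqref{e3.2} add up to $-\int_{F^h}\td_g(TD)\ch_g(E)J_g(L)$, which cancels the second term. This proves \eqref{e1.3} for $M$.

\emph{Projective bundles.} Let $S^1$ act trivially on $V|_{X^{S^1}}$. The fixed components of $P=\PP(V)$ are the manifolds $P_F=\PP(V|_F)$. Their cells are the sets $p^{-1}(X_F^+)$, and their normal bundles $N^P$ are isomorphic to $p^*N$. On a chart of $X$ the bundle $V$ has a frame of weight zero. So over the chart, $P$ is the product with a projective space on which $S^1$ acts trivially. Pull-back of forms therefore induces morphisms of all the exact sequences in Definition \ref{d3.2}, and it sends each monomial \eqref{e3.1} to the same monomial. Thus the localization isomorphisms carry $p^*$ to the alternating product of the maps
\[
p^*:\lambda(F,E\otimes\mS_F)\to\lambda(P_F,E\otimes\mS_F).
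\]

Since $S^1$ acts trivially on $P_F$, the form $\theta_g$ for $P\to X$ equals the form $\theta_h$ for $P_F\to F$. Let $\wi\td_g(p^*N,N^P)$ be the Bott--Chern class of the two metrics on the normal bundle. Splitting $\mT_p$ by weights gives
\[
\wi\td_g(\mT_p)=\wi\td_h(\mT_{p|P_F})\td_g(p^*N)+\td_h(TP_F)\,\wi\td_g(p^*N,N^P).
\]
Apply \eqref{e1.4} to $P_F\to F$ and the bundles $(E\otimes\mS_F)_k$. Then apply \eqref{e1.1} to pass from the metric of $p^*\mS_F$ to that of $\mS_{P_F}$. By \eqref{e3.4} and the last display, the total is the right side of \eqref{e1.4} for $P\to X$. The integrals involving $J_g$ cancel because $p_*\td_h(T_p)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3.3}]
By Proposition \ref{p3.4}, the defect \eqref{e3.3} is independent of the metrics and satisfies (D2) and (D3). Property (D1) is clear. If $S^1$ acts trivially on $X$, then $N=0$ and $\sigma$ is the identity, so $M(X,E)$ is the Laurent polynomial $Q_{hq}(X,E)$. This is (D4). Theorem \ref{t2.1} gives $\delta=0$. In other words, $M(X,E)$ is the expansion of an element of $\mR$ which equals $Q_{hq}(X,E)$ for all but finitely many $q\in S^1$.

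On $S^1\setminus A_h$ the set $X^{hq}$ is constant. So the small time expansion of the equivariant heat trace is locally uniform in $q$, and $Q_{hq}(X,E)$ is continuous (see the proof of \cite[Lemma 2.3]{KR02}, or \cite{BG00}). Hence the rational function has no pole on $S^1\setminus A_h$ and equals $Q_{hq}(X,E)$ at every point of this set.
\end{proof}

\subsection{Tori and isolated fixed points}\label{s3.4}

\begin{proof}[Proof of Corollary \ref{c0.2}]
Choose a circle subgroup of $G$ with $X^{S^1}=X^G$ and a complementary torus $H$. Since $H$ acts trivially on each $F$, we have $M(X,E)=\sum_km_k(h)q^k$ with Laurent polynomials $m_k$ on $H$, which vanish for $k\gg0$. For $l\geq0$ let $H_l$ be the set of $h\in H$ for which the linear system
\[
\sum_{i=0}^lb_i\,m_{k-i}(h)=0\qquad(k<-l)
\]
has a nonzero solution. It is the common zero set of the minors of size $l+1$. By Theorem \ref{t3.3}, $H=\bigcup_lH_l$. By Baire's theorem some $H_l$ has an interior point, so its minors vanish identically. The system then has a nonzero solution in Laurent polynomials $b_i(h)$. Put $b=\sum b_iq^i$. Then $a=bM(X,E)$ is a Laurent polynomial on $G$, and Theorem \ref{t3.3} gives $b(hq)Q_{hq}(X,E)=a(hq)$ for $q\notin A_h$.
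\end{proof}

\begin{proof}[Proof of Corollary \ref{c0.3}]
If $F$ is a point, its torsion and $R(TF)$ vanish. The basis vector of $\mS_F$ indexed by $(\alpha,\beta)$ has squared Fock norm $\alpha!/\beta!$. Let $k(\alpha,\beta)$ be its weight. The identity $\sum_{n\geq1}\log(n!)\,x^n=(1-x)^{-1}\sum_{n\geq1}\log n\;x^n$ gives
\[
\sum_{\alpha,\beta}q^{k(\alpha,\beta)}\log(\alpha!/\beta!)=\ch_q(\mS_F)J_q(N).
\]
By \eqref{e3.4}, the series \eqref{e0.6} therefore equals $\sum_kq^k\log|\sigma_k|_0^2$.
\end{proof}

\begin{eg}
Let $X=\PP^1_{\rm rot}$ with $|\partial_z|^2=(1+|z|^2)^{-2}$, and let $E=\mO(\ell)$, $\ell\geq0$, with the Fubini--Study metric and weight zero at $z=0$. With $w=1/z$, the instanton complex is the map $\C[z]\to w^{-1}\C[w^{-1}]$ which sends $z^j$ to $w^{\ell-j}$ for $j>\ell$ and to $0$ otherwise. The section $z^j$, $j\leq\ell$, has squared $L^2$ norm $j!(\ell-j)!/(\ell+1)!$. Corollary \ref{c0.3} gives
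\[
Q_q(\PP^1,\mO(\ell))=\sum_{j=0}^{\ell}q^{-j}\log\frac{(\ell+1)!}{j!\,(\ell-j)!},
\]
in agreement with K\"ohler's computation from the spectrum \cite{K93}.
\end{eg}

\subsection{Actions without fixed points}\label{s3.5}

We now take $G=S^1$ and assume that $X$ is connected and $X^{S^1}=\emptyset$. The role of the fixed point set is taken over by the locus in $H^1(X,\mO)$ where the twists of $E$ have cohomology.

\begin{proof}[Proof of Theorem \ref{t0.4}]
\emph{Step 1. Twisting shifts the weights.} Let $\xi$ generate the action, with period $1$, and let $\omega$ be the K\"ahler form. A harmonic $1$-form $\beta$ is closed and invariant, so $\beta(\xi)$ is constant. If all these constants were zero, then $\int_X\beta\wedge i_\xi\omega\wedge\omega^{\dim X-1}$ would vanish for all $\beta$. By the hard Lefschetz theorem $i_\xi\omega$ would be exact, and $\xi$ would have a zero. Hence $d>0$.

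The map $\beta\mapsto a=2\pi i\beta^{0,1}$ identifies the real harmonic $1$-forms with the space $\mathcal H$ of antiholomorphic $1$-forms. Let $\Gamma\subset\mathcal H$ be the lattice corresponding to integral periods. With $I$ the complex structure of $X$, consider the complex linear function
\[
z(a)=a(\xi)/\pi=-\beta(I\xi)+i\beta(\xi),
\]
and put $w=\im z$. Then $w(\Gamma)=d\Z$. Let $E_a$ be $E$ with the operator $\bar\partial+a\wedge$ and with the same metric and action.

If $\beta$ corresponds to $\gamma\in\Gamma$, the function $u=\exp(2\pi i\int\beta)$ satisfies $\bar\partial u=\gamma u$ and $u(q\cdot x)=q^{w(\gamma)}u(x)$. In particular $X^q=\emptyset$ if $q^d\neq1$. Multiplication by $u$ is a holomorphic isometry $E_{a+\gamma}\to E_a$ which lowers weights by $w(\gamma)$. So
\begin{equation}\label{e3.9}
T_q(X,E_{a+\gamma})=q^{w(\gamma)}T_q(X,E_a),\qquad H^\bullet(X,E_{a+\gamma})_{k+w(\gamma)}\simeq H^\bullet(X,E_a)_k .
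\end{equation}

\emph{Step 2. The isomorphisms $\sigma_k$.} Let $\Sigma_k$ be the analytic set of $a\in\mathcal H$ with $H^\bullet(X,E_a)_k\neq0$. The spectral projection onto the small eigenvalues is locally continuous in $a$, so only finitely many $\Sigma_k$ meet a given compact set. By \eqref{e3.9} and the compactness of $\mathcal H/\Gamma$, the function $w$ is bounded on each $\Sigma_k$. In particular $\Sigma_k\neq\mathcal H$. The holomorphic line bundle $\lambda_k=\det H^\bullet(X,E_a)_k$ on $\mathcal H$ thus has a canonical meromorphic section $s_k$, equal to $1$ outside $\Sigma_k$ \cite{KM76}. Let $Z_k$ be its divisor.

Put $\Gamma_0=\Gamma\cap\ker w$. The support of $Z_k$ is $\Gamma_0$-invariant and has compact image in $\mathcal H/\Gamma_0$. By the maximum principle the pluriharmonic function $w$ is locally constant on this support, and hence so is $z$. Thus the components of $Z_k$ are hyperplanes $z=\mathrm{const}$.

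If all $Z_k$ vanish, put $\varphi_k=1$. Otherwise $z(\Gamma_0)$ preserves a nonempty discrete subset of $\C$. It also spans $\R$, so $z(\Gamma_0)=\rho\Z$ with $\rho>0$. Then $z(\Gamma)$ is a lattice in $\C$. This means that the plane spanned by $\xi$ and $I\xi$ in $H_1(X,\R)$ is rational, that is, the $\C^*$-orbits in the Albanese torus are elliptic curves. In this case $Z_k$ is the divisor of a finite product
\begin{equation}\label{e3.10}
\varphi_k(a)=\prod_j\Big(2\sin\frac{\pi(z(a)-z_{kj})}{\rho}\Big)^{n_{kj}},\qquad n_{kj}\in\Z,
\end{equation}
which is unique up to sign. In both cases
\begin{equation}\label{e3.11}
\sigma_k(a)=(\varphi_k/s_k)(a)
\end{equation}
is a nowhere vanishing holomorphic section of $\lambda_k^{-1}$, and we set $\sigma_k=\sigma_k(0)$. By \eqref{e3.9},
\begin{equation}\label{e3.12}
\varphi_{k+w(\gamma)}(a+\gamma)=\pm\varphi_k(a),\qquad|\sigma_{k+w(\gamma)}(a+\gamma)|=|\sigma_k(a)| .
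\end{equation}

\emph{Step 3. Summation.} Let $a$ vary in a bounded open set. There is $k_0$ such that $\sigma_k(a)=\varphi_k(a)$ for $|k|>k_0$. Choose $\gamma_1\in\Gamma$ with $w(\gamma_1)=d$. In the case \eqref{e3.10} put $\tau=\exp(2\pi iz(\gamma_1)/\rho)$, so that $|\tau|<1$. We have
\[
\log|2\sin\zeta|^2=\pm2\im\zeta+\log|1-e^{\pm2i\zeta}|^2 .
\]
Fix $k_1$. By \eqref{e3.12}, as $m\to+\infty$ and likewise as $m\to-\infty$, the function $\log|\varphi_{k_1+dm}(a)|^2$ is an affine function of $(m,w(a))$ plus a finite sum $\sum_jn_j\log|1-c_j(a)\tau^{|m|}|^2$, with $c_j$ holomorphic.

Expand the logarithms. We see that $\sum_{k>k_0}q^k\log|\sigma_k(a)|^2$ converges for $|q|<1$ and extends meromorphically to $\C$. Its poles on the unit circle satisfy $q^d=1$. The same holds for the sum over $k<-k_0$, in the variable $q^{-1}$. So for $q^d\neq1$ each of the two tails has an Abel sum, locally uniformly in $a$, and this sum is pluriharmonic in $a$. We also see that the right side of \eqref{e0.8} extends meromorphically to $\C^*$. It is a Laurent polynomial when all $Z_k$ vanish.

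\emph{Step 4. The formula.} Fix $q\in S^1$ with $q^d\ne1$, and consider the function
\[
f(a)=T_q(X,E_a)-\sum_kq^k\log|\sigma_k(a)|^2
\]
on $\mathcal H$, where the sum is an Abel sum. Locally, the part $T_q(X,E_a)-\sum_{|k|\leq k_0}q^k\log|\sigma_k(a)|^2$ is the logarithm of the squared equivariant Quillen norm of the sections $\sigma_k^{-1}$. It is smooth by the argument of \cite[III, \S1]{BGS88}, applied weight by weight. Indeed, the eigenspaces below a level outside the spectrum form a smooth finite dimensional complex whose determinants are the $\lambda_k$, and the rest of the spectrum contributes a smooth function.

Outside $\bigcup_k\Sigma_k$ the cohomology vanishes, and $X^q$ is empty. The double transgression formula for equivariant torsion forms \cite[\S2]{Ma00}, applied to $X\times\mathcal H\to\mathcal H$, then gives $dd^cT_q(X,E_a)=0$. The functions $\log|\sigma_k|^2=\log|\varphi_k|^2$ are also pluriharmonic there. By smoothness, $f$ is pluriharmonic on all of $\mathcal H$.

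By \eqref{e3.9} and \eqref{e3.12}, $f(a+\gamma)=q^{w(\gamma)}f(a)$. So $f$ is bounded, and hence constant. Since $q^d\neq1$, the constant is zero. Taking $a=0$ gives \eqref{e0.8}. The last assertion of the theorem is checked in the following example.
\end{proof}

\begin{eg}\label{ex3.7}
Let $X=\C/(\Z+iy\Z)$ with $y>0$ and a flat metric. Let $S^1=\R/\Z$ act by translations, and let $E=\mO$. Then $d=1$ and $z(\Gamma)=y^{-1}\Z+i\Z$. The set $\Sigma_k$ is given by $z\in ik+y^{-1}\Z$. Near each of its points exactly one Fourier mode contributes to the cohomology, and $\bar\partial+a\wedge$ acts on that mode by a function with a simple zero. Hence $s_k$ has simple poles, and
\[
\varphi_k=\big(2\sin\pi y(z-ik)\big)^{-1},\qquad\log|\sigma_k|^2=-\log\big(4\sinh^2(\pi ky)\big)\quad(k\neq0).
\]
With $\tau=e^{-2\pi y}$, formula \eqref{e0.8} gives, for $q\neq1$,
\[
T_q(X,\mO)=\log|\sigma_0|^2-\frac{4\pi y\,q}{(1-q)^2}
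+\sum_{n\geq1}\frac2n\Big(\frac{q\tau^n}{1-q\tau^n}+\frac{q^{-1}\tau^n}{1-q^{-1}\tau^n}\Big).
\]
Here $Q_q=T_q$ because $X^q=\emptyset$. The right side has a pole at $q=\tau^{n}$ for every $n\in\Z$. So $Q_q(X,\mO)$ does not agree with a rational function on any arc of $S^1$.
\end{eg}

\end{document}
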